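\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\intv}{\mathbb{I}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\title{The Cone of Bigraded Betti Tables is Locally Polyhedral and Has Every Pointed Rational Cone as a Face}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
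Boij--S\"oderberg theory describes the cone of Betti tables of standard graded modules. We solve the corresponding problem for bigraded modules over $K[t_1,t_2]$, that is, for $2$D persistence modules. An explicit system of linear inequalities, with polynomially many auxiliary unknowns, characterizes the Betti tables through its integer solutions and their cone through its real solutions. Consequently the cone is rational polyhedral on every finite grid, does not depend on the field, and admits a polynomial-time membership test. Adapting a construction of Buchet and Escolar, we then show that every pointed rational polyhedral cone occurs as a face, and that recognizing the Betti tables themselves is NP-complete. Finally, we show that for four or more parameters, membership in the cone is undecidable.
\end{abstract}

\noindent\textbf{Keywords} Boij--S\"oderberg theory, Multigraded Betti numbers, Multidimensional persistence\\
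\textbf{Mathematics Subject Classification (2020)} 13D02, 16G20, 55N31

\section{Introduction}

The Betti table of a graded module records the degrees of the generators in its minimal free resolution. Which tables occur is a basic question of commutative algebra. For the standard grading of a polynomial ring, Boij and S\"oderberg \cite{BS} conjectured, and Eisenbud and Schreyer \cite{ES} proved, an answer up to scalar multiples: the tables of finite length modules span a cone whose extremal rays come from pure resolutions. In any finite range of degrees this cone is rational polyhedral, and it is independent of the field. Erman \cite{Erman} deduced that the monoid of tables in such a range is finitely generated.

The same question can be asked for the fine grading of $K[t_1,\dots,t_n]$ by $\ZZ^n$. The modules are then the $n$D persistence modules, and their Betti numbers have served as invariants in topological data analysis since the work of Carlsson and Zomorodian \cite{CZ}. For $n=2$ they can be computed efficiently \cite{LW}. Describing the cone for finer gradings is one of the standing problems of Boij--S\"oderberg theory \cite{Floystad,BEK,ErmanSam}.

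Two partial results are known for $n=2$. Boij and Fl\o ystad \cite{BF} described the cones of tables that become pure of a given type after passing to total degrees. Berkesch, Erman and Kummini \cite{BEK} found a family of extremal rays, given by tables whose support meets each grid line in zero or two points and is connected along these lines. To our knowledge, there has been no description of the whole cone, and it was not known whether it is locally polyhedral or independent of the field.

Our main result gives such a description, both for the cone and for the tables themselves (see Sec.~\ref{sec:background} for the definitions).

\begin{theorem}\label{thm:main}
Let $B$ be the $w\times h$ grid. There is an explicit system of $O(w^2h)$ homogeneous linear equations and inequalities, with integer coefficients independent of $K$, in the entries of a table $\beta$ and $O(w^2h)$ auxiliary unknowns, with the following properties.
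\begin{enumerate}
\item $\beta$ is the Betti table of a $2$D persistence module supported in $B$ if and only if it extends to an integer solution.
\item $\beta$ lies in the cone spanned by these tables if and only if it extends to a real solution.
\end{enumerate}
\end{theorem}

The system is \eqref{eq:A}--\eqref{eq:D} below. Its unknowns are the barcodes of the rows of the module and of the images between consecutive rows. It presents the cone as a projection, much as hives present the Horn cone \cite{KT}.

One might hope to replace the projection by a short list of extremal rays, as in the standard graded case. Our second result shows that the rays and faces are as varied as Theorem~\ref{thm:main} allows.

\begin{theorem}\label{thm:faces}
Every pointed rational polyhedral cone is linearly isomorphic to a face of the cone of Betti tables of $2$D persistence modules.
\end{theorem}

The proof rests on an idea of Buchet and Escolar \cite{BE}, who showed that any $1$D persistence module is a row of an indecomposable $2$D persistence module. They stack rows so that prescribed intervals are reached from a family of nested intervals, and tie that family together by mapping a single interval, a cone, into all of its members. They then attach the dual construction on the other side. In their work the cone ties together the scalars of an endomorphism. Here it ties together multiplicities, which gives Theorem~\ref{thm:faces}. We also let each interval carry a pair of flags, whose relative position is invisible in the Betti table, and this gives the following.

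\begin{theorem}\label{thm:np}
Over any field, it is NP-complete to decide whether a table is the Betti table of a $2$D persistence module. The problem remains NP-hard for tables $\beta$ such that $2\beta$ is a Betti table.
\end{theorem}

For a different NP-hard problem on $2$D modules, the computation of the interleaving distance, see \cite{BBK}. Finally, Theorem~\ref{thm:main} has no analogue for many parameters. We derive this from a theorem of K\"uhne and Yashfe \cite{KY} on matroids.

\begin{theorem}\label{thm:four}
Let $n\geq 4$. Over any field, no algorithm decides whether an integer table lies in the cone of Betti tables of $n$D persistence modules. This cone also depends on the characteristic of the field.
\end{theorem}

Sections~\ref{sec:background} and~\ref{sec:tools} contain definitions and tools. We prove Theorem~\ref{thm:main} in Section~\ref{sec:inequalities}. Section~\ref{sec:combs} gives the main construction, which we apply to faces in Section~\ref{sec:faces} and to complexity in Section~\ref{sec:np}. Section~\ref{sec:nD} treats $n$D persistence modules.

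\section{Background}\label{sec:background}

We fix a field $K$. An \emph{$n$D persistence module} is a functor $M$ from the poset $\ZZ^n$ to $K$-vector spaces, or equivalently a $\ZZ^n$-graded $K[t_1,\dots,t_n]$-module. Modules have finite total dimension unless we say otherwise.

\subsection{$1$D persistence modules}

For $b<d$, the \emph{interval} $\intv[b,d)$ is the $1$D module equal to $K$ at the points $b\leq x<d$ and to zero elsewhere, with identity maps inside its support. Every $1$D module $X$ decomposes as
\[
X\cong\bigoplus_{b<d}\intv[b,d)^{m(b,d)}
\]
for a unique array $m$, its \emph{barcode}. The barcode is determined by the ranks of the maps $X(b)\to X(x)$. Each summand $\intv[b,d)$ contributes a \emph{birth} at $b$ and a \emph{death} at $d$. Thus the numbers of births and of deaths at $x$ are the dimensions of the cokernel and of the kernel of $X(x-1)\to X(x)$.

If $X$ is supported in $[1,w]$, its barcode is indexed by the pairs $1\leq b<d\leq w+1$. For any array $a$ indexed by these pairs we put
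\[
a^{\to}(b,d)=\sum_{d'\geq d}a(b,d'),\qquad a^{\gets}(b,d)=\sum_{b'\leq b}a(b',d),
\]
and $a^{\to}(b,w+2)=0$.

\subsection{Betti tables and their cone}

A \emph{table} is a finitely supported family $\beta=(\beta_i(p))$ of nonnegative real numbers, with $0\leq i\leq n$ and $p\in\ZZ^n$. The \emph{Betti table} $\beta(M)$ has entries $\beta_i(p)=\dim\Tor_i(M,K)_p$. This is the dimension of the $i$th homology of the Koszul complex, whose $i$th term is $\bigoplus_{|J|=i}M(p-\sum_{j\in J}e_j)$. For any table, let
\[
H_\beta(p)=\sum_{p'\leq p}\sum_i(-1)^i\beta_i(p').
\]
Taking Euler characteristics gives
\begin{equation}\label{eq:hilbert}
\dim M(p)=H_{\beta(M)}(p).
\end{equation}

Betti tables add under direct sums, so they form a monoid. The \emph{cone of Betti tables} consists of their nonnegative real combinations. An integer table lies in the cone if and only if one of its positive multiples is a Betti table. The functionals $\beta_i(p)$ and $H_\beta(p)$ are nonnegative on the cone, so requiring any set of them to vanish defines a face.

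For $n=2$, let $B=[1,w]\times[1,h]$ and $B^+=[1,w+1]\times[1,h+1]$. We write $\cS(B)$ for the monoid of Betti tables of modules supported in $B$, and $\cC(B)$ for the cone it spans. These tables are supported in $B^+$, and $\cC(B)$ is a face of the whole cone. Up to translation, every Betti table lies in some $\cS(B)$.

\section{Tools}\label{sec:tools}

\subsection{Stacking}

As in \cite{BE}, we view a $2$D module $M$ as the sequence of its \emph{rows} $X_y=M(-,y)$, which are $1$D modules, together with morphisms $\phi_y\colon X_{y-1}\to X_y$. Any such sequence defines a $2$D module. Row $y$ of the Betti table depends only on $\phi_y$.

\begin{lemma}[Stacking]\label{lem:stacking}
Let $N=\Ker\phi_y$ and $C=\Coker\phi_y$. Then, counting at $x$,
\begin{align*}
\beta_0(x,y)&=\#\text{births of }C,\\
\beta_1(x,y)&=\#\text{deaths of }C+\#\text{births of }N,\\
\beta_2(x,y)&=\#\text{deaths of }N.
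\end{align*}
\end{lemma}
\begin{proof}
For a $1$D module $X$, let $\mathsf K(X)$ be the complex $X(x-1)\to X(x)$ in degrees $1$ and $0$. The Koszul complex of $M$ at $(x,y)$ is the mapping cone of $\mathsf K(\phi_y)$. It contains $\mathsf K(N)$, shifted to degrees $2$ and $1$, and the quotient is quasi-isomorphic to $\mathsf K(C)$. The connecting maps in homology vanish for degree reasons.
\end{proof}

We will mostly use three special cases. If row $y$ of the table is zero, then $\phi_y$ is an isomorphism. If its only nonzero entries are $\beta_0(b,y)=\beta_1(d,y)=1$, then $\phi_y$ is injective with cokernel $\intv[b,d)$. If they are $\beta_1(b,y)=\beta_2(d,y)=1$, then $\phi_y$ is surjective with kernel $\intv[b,d)$.

A \emph{lower half} is a sequence of rows $X_y$, $y\leq0$, almost all zero, with morphisms between them. Lemma~\ref{lem:stacking} gives it a table in the rows $y\leq 0$. An \emph{upper half} has rows $X_y$, $y\geq 0$, and a table in the rows $y\geq1$. Two halves with isomorphic rows $X_0$ can be stacked, and the table of the resulting module is the sum of their tables. For $c\in\ZZ$, the \emph{dual} $M^\vee(x,y)=M(c-x,-y)^*$ satisfies
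\begin{equation}\label{eq:dual}
\beta_i(M^\vee)(x,y)=\beta_{2-i}(M)(c+1-x,1-y).
\end{equation}
Duality exchanges lower and upper halves.

\begin{lemma}\label{lem:split}
Suppose that $0=X^0\subseteq\dots\subseteq X^\ell$ are $1$D modules with $X^i/X^{i-1}\cong\intv[b_i,d_i)$ and $b_1<\dots<b_\ell$. Then $X^\ell\cong\bigoplus_i\intv[b_i,d_i)$.
\end{lemma}
\begin{proof}
Lift the generator of $X^i/X^{i-1}$ to $e\in X^i(b_i)$. Its image at $d_i$ lies in $X^{i-1}(d_i)$. The module $X^{i-1}$ has no births after $b_i$, so we can subtract an element of $X^{i-1}(b_i)$ from $e$ to make this image zero. This splits the $i$th extension.
\end{proof}

\subsection{Two subspaces of a filtered space}

Let $0=P_0\subseteq P_1\subseteq\dots\subseteq P_r=P$ be finite-dimensional vector spaces. The \emph{jumps} of a subspace $U\subseteq P$ are the numbers $\dim(U\cap P_i)-\dim(U\cap P_{i-1})$.

\begin{lemma}\label{lem:two}
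Let $P$ have jumps $p_i$, and let $Z\subseteq P$ have jumps $z_i$. Let $k_i$ and $s$ be integers. There is a subspace $U\subseteq P$ with jumps $k_i$ and $\dim(U\cap Z)=s$ if and only if $0\leq k_i\leq p_i$ for all $i$ and
\[
\max_{0\leq l\leq r}\ \sum_{i\leq l}(z_i+k_i-p_i)\ \leq\ s\ \leq\ \sum_i\min\{z_i,k_i\}.
\]
\end{lemma}

The proof, which works over every field, is in Appendix~\ref{appendix}.

\subsection{Flags}

Let $E$ be a vector space of dimension $\ell$. A \emph{flag} $F$ is a chain $0=F_0\subset F_1\subset\dots\subset F_\ell=E$ with $\dim F_i=i$. Two flags $F,G$ are in \emph{relative position} $\pi$, a permutation, if some basis $e_1,\dots,e_\ell$ satisfies $F_i=\langle e_j: j\leq i\rangle$ and $G_i=\langle e_j:\pi(j)\leq i\rangle$.

For integers $a=(a_1<\dots<a_\ell)$, let $F[a]$ be the submodule of the constant $1$D module $E$ given by
\[
F[a](x)=F_i,\qquad i=\#\{j: a_j\leq x\}.
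\]
It has infinite support, but a quotient $F[b]/G[d]$, defined when $G[d]\subseteq F[b]$, has finite support. If $b_\ell<d_1$ and $F,G$ are in relative position $\pi$, then
\begin{equation}\label{eq:band}
F[b]/G[d]\cong\bigoplus_{j}\intv[b_j,d_{\pi(j)}).
\end{equation}
Likewise $F[b]/F[d]\cong\bigoplus_j\intv[b_j,d_j)$ whenever $b_j<d_j$ for all $j$.

\section{The inequalities}\label{sec:inequalities}

Let $\beta$ be a table supported in $B^+$. The unknowns are nonnegative arrays $m_1,\dots,m_h$ and $\bar m_1,\dots,\bar m_{h+1}$, indexed by $1\leq b<d\leq w+1$. Put $m_0=m_{h+1}=0$ and
\[
\kappa_y=m_{y-1}-\bar m_y,\qquad \gamma_y=m_y-\bar m_y\qquad(1\leq y\leq h+1).
\]
For every $(x,y)\in B^+$ we require
\begin{gather}
H_\beta(x,y)=\sum_{b\leq x<d}m_y(b,d),\label{eq:A}\\
\kappa_y^{\to}\geq0,\qquad\gamma_y^{\gets}\geq0,\label{eq:B}\\
\max_{b<x}\kappa_y^{\gets}(b,x)\ \leq\ \beta_2(x,y)\ \leq\ \sum_{b<x}\min\{m_{y-1}(b,x),\,\kappa_y^{\to}(b,x)\},\label{eq:C}\\
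\max_{d>x}\gamma_y^{\to}(x,d)\ \leq\ \beta_0(x,y)\ \leq\ \sum_{d>x}\min\{m_y(x,d),\,\gamma_y^{\gets}(x,d)\}.\label{eq:D}
\end{gather}
Empty maxima and sums are zero. The maxima and minima will be removed at the end of the proof.

We first treat a single surjection. The criterion $\kappa^{\to}\geq0$ for its existence is the induced matching of Bauer and Lesnick \cite{BL}. We also need to control the deaths of the kernel.

\begin{proposition}\label{prop:epi}
Let $X$ and $Y$ be $1$D modules supported in $[1,w]$, with barcodes $m$ and $\bar m$, and let $\kappa=m-\bar m$. Let $s_1,\dots,s_{w+1}$ be nonnegative integers. There is a surjection $X\to Y$ whose kernel has $s_x$ deaths at each $x$ if and only if $\kappa^{\to}\geq0$ and, for all $x$,
\begin{equation}\label{eq:epi}
\max_{b<x}\kappa^{\gets}(b,x)\leq s_x\leq\sum_{b<x}\min\{m(b,x),\kappa^{\to}(b,x)\}.
\end{equation}
\end{proposition}
\begin{proof}
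Filter $X(x-1)$ by the images $F_b$ of the spaces $X(b)$, $b<x$. Its jumps are $m^{\to}(b,x)$. The kernel $Z$ of $X(x-1)\to X(x)$ has jumps $z_b=m(b,x)$.

Call a subspace $U\subseteq X(x-1)$ \emph{correct} if its jumps are $k_b=\kappa^{\to}(b,x)$. The image of $X(b)$ in $X(x-1)/U$ has dimension $\dim F_b-\dim(F_b\cap U)$. So $U$ is correct exactly when this number equals the rank of $Y(b)\to Y(x-1)$ for all $b<x$. Since ranks determine barcodes, a submodule $N\subseteq X$ satisfies $X/N\cong Y$ if and only if all the spaces $N(x-1)$ are correct.

Suppose that $N(x)$ is correct, or that $x=w+1$ and $N(x)=0$. Let $P$ be the preimage of $N(x)$ in $X(x-1)$. The quotient $F_b/(F_b\cap P)$ is the image of $X(b)$ in $X(x)/N(x)$, so $P$ has jumps
\[
p_b=m^{\to}(b,x)-\bar m^{\to}(b,x+1).
\]
In particular
\[
p_b-k_b=\bar m(b,x)\geq0,\qquad z_b+k_b-p_b=\kappa(b,x).
\]
The subspaces $N(x-1)$ that map into $N(x)$ are exactly the subspaces $U\subseteq P$. We have $Z\subseteq P$, and the number of deaths of $N$ at $x$ is $\dim(U\cap Z)$. By Lemma~\ref{lem:two}, there is a correct $U\subseteq P$ with $\dim(U\cap Z)=s_x$ if and only if $\kappa^{\to}(b,x)\geq0$ for all $b<x$ and \eqref{eq:epi} holds at $x$.

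This proves necessity. The condition does not depend on the choice of $N(x)$, so it also lets us construct $N$ by descending induction on $x$.
\end{proof}

Taking dual vector spaces and reversing the line exchanges births with deaths, and the operation ${}^{\to}$ with ${}^{\gets}$. We obtain the dual statement: with $\gamma=m-\bar m$, there is an injection $Y\to X$ whose cokernel has $g_x$ births at each $x$ if and only if $\gamma^{\gets}\geq0$ and
\begin{equation}\label{eq:mono}
\max_{d>x}\gamma^{\to}(x,d)\leq g_x\leq\sum_{d>x}\min\{m(x,d),\gamma^{\gets}(x,d)\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We pass from a module to an integer solution and back, and then linearize.

\paragraph{From a module to a solution}
Let $M$ be supported in $B$. Take for $m_y$ the barcode of the row $X_y$, and for $\bar m_y$ the barcode of the image $Y_y$ of $\phi_y$. Equation~\eqref{eq:A} is \eqref{eq:hilbert}. By Lemma~\ref{lem:stacking}, the kernel of $X_{y-1}\to Y_y$ has $\beta_2(x,y)$ deaths at $x$, and the cokernel of $Y_y\to X_y$ has $\beta_0(x,y)$ births at $x$. Proposition~\ref{prop:epi} and its dual give \eqref{eq:B}--\eqref{eq:D}.

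\paragraph{From a solution to a module}
Given an integer solution, let $X_y$ and $Y_y$ have barcodes $m_y$ and $\bar m_y$. Proposition~\ref{prop:epi} and its dual provide morphisms
\[
X_{y-1}\twoheadrightarrow Y_y\hookrightarrow X_y
\]
whose kernel and cokernel have the deaths and births prescribed by $\beta_2$ and $\beta_0$. Stacking the composites gives a module $M$ supported in $B$ with $\beta_2(M)=\beta_2$ and $\beta_0(M)=\beta_0$. By \eqref{eq:A}, $H_{\beta(M)}=H_\beta$ on $B^+$. Both tables are supported in $B^+$, so their alternating sums agree at every point. Hence $\beta_1(M)=\beta_1$.

\paragraph{Linearization}
Each lower bound in \eqref{eq:C} and \eqref{eq:D} is a list of linear inequalities. Replace the upper bound in \eqref{eq:C} by new unknowns $u_y(b,x)\geq0$ with
\[
u_y(b,x)\leq m_{y-1}(b,x),\qquad u_y(b,x)\leq\kappa_y^{\to}(b,x),\qquad \beta_2(x,y)=\sum_{b<x}u_y(b,x),
\]
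and treat \eqref{eq:D} in the same way. This is an equivalent condition over the integers and over the reals. The resulting system has the stated size, and we have proved part~1.

Its real solutions form a rational polyhedral cone, which is spanned by its integer points. The projection of this cone to the coordinates of $\beta$ is therefore spanned by $\cS(B)$. This is part~2.
\end{proof}

\begin{corollary}\label{cor:main}
The monoid $\cS(B)$ is finitely generated and independent of $K$. The cone $\cC(B)$ is rational polyhedral and independent of $K$. Membership of a rational table in $\cC(B)$ can be decided in time polynomial in $w$, $h$ and the bit size of the table.
\end{corollary}
\begin{proof}
Apply Gordan's lemma and linear programming \cite{Schrijver} to the system.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also covers finitely generated modules of infinite total dimension. If such a module has its Betti table in $B$, then truncating it to $B$ does not change the entries in $B$. Conversely, a module on $B$ extends upward and to the right by identity maps, and the extension has no Betti numbers outside $B$. So the tables of finitely generated modules that lie in $B$ are exactly the restrictions to $B$ of the elements of $\cS(B)$.
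\end{remark}

\section{Main Construction}\label{sec:combs}

We now build lower halves whose last row is a direct sum of pieces that constrain each other. We call them combs, and the pieces their teeth.

\begin{definition}[Comb]
A \emph{comb} consists of integers $\ell,q\geq1$, a permutation $\pi$ of $\{1,\dots,\ell\}$ and, for each $k=1,\dots,q$, two strictly increasing sequences $t^k,u^k$ of $\ell$ negative integers.

A \emph{filling} of the comb is a sequence of flags $F^0,\dots,F^q$ in an $\ell$-dimensional space $E$, such that $F^0,F^q$ are in relative position $\pi$ and $F^k[u^k]\subseteq F^{k-1}[t^k]$ for all $k$. Its \emph{teeth} are the $1$D modules
\[
W_k=F^{k-1}[t^k]/F^k[u^k],\qquad k=1,\dots,q.
\]
\end{definition}

The tooth $W_k$ is supported in the interior of the \emph{window}
\[
J_k=\big[\min\{t^k_1,u^k_1\}-1,\ \max\{t^k_\ell,u^k_\ell\}\big].
\]
The rest of the construction uses the positive columns. For $0\leq k\leq q$, put $a^k=(k\ell+1,\dots,k\ell+\ell)$.

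The \emph{table of the comb} occupies $(2q+1)\ell$ consecutive rows, each with two entries equal to $1$. The rows come in blocks of $\ell$. The first block is Create. It is followed by Cone$(k)$ and Separate$(k)$, for $k=q,q-1,\dots,1$. The $i$th row of a block has its entries in the following columns.
\begin{center}
\begin{tabular}{l|ccc}
block & $\beta_0$ & $\beta_1$ & $\beta_2$\\\hline
Create & $a^0_i$ & $a^q_{\pi(i)}$ & \\
Cone$(k)$ & $t^k_i$ & $a^{k-1}_i$ & \\
Separate$(k)$ & & $u^k_i$ & $a^k_i$
\end{tabular}
\end{center}
The table does not involve a filling.

\begin{lemma}\label{lem:build}
For every filling there is a sequence of rows that starts at $0$, ends at $\bigoplus_kW_k$, and has the table of the comb.
\end{lemma}
\begin{proof}
Put $Y_k=F^0[a^0]/F^k[a^k]$, so that $Y_0=0$.

\paragraph{Create}
By \eqref{eq:band}, the map $0\to Y_q$ has cokernel $\bigoplus_i\intv[a^0_i,a^q_{\pi(i)})$.

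\paragraph{Cone}
We have inclusions $F^k[a^k]\subseteq F^{k-1}[a^{k-1}]\subseteq F^0[a^0]\subseteq F^{k-1}[t^k]$. The diagonal map therefore gives an exact sequence
\[
0\to Y_k\to Y_{k-1}\oplus\frac{F^{k-1}[t^k]}{F^k[a^k]}\to\frac{F^{k-1}[t^k]}{F^{k-1}[a^{k-1}]}\to0,
\]
whose last term is $\bigoplus_i\intv[t^k_i,a^{k-1}_i)$. Every interval of $Y_{k-1}$ is strictly nested in every interval of the other summand. For $\ell=1$ and $k\geq2$, this is the coning step of \cite{BE} for two intervals.

\paragraph{Separate}
The surjection $F^{k-1}[t^k]/F^k[a^k]\to W_k$ has kernel $F^k[u^k]/F^k[a^k]\cong\bigoplus_i\intv[u^k_i,a^k_i)$.

\medskip
Factor each of these injections and surjections into $\ell$ maps, by adding or removing one interval at a time in the order $i=1,\dots,\ell$. Use the identity on all other summands. The rows pass from $Y_k$ to $Y_{k-1}\oplus W_k$ for each $k$, and Lemma~\ref{lem:stacking} gives the table.
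\end{proof}

Conversely, the table forces the last row to have this form, even in the presence of other teeth.

\begin{lemma}[Rigidity]\label{lem:rigid}
Suppose that the windows $J_1,\dots,J_q$ are pairwise disjoint. Let $O$ be a $1$D module supported in negative columns outside these windows. If a sequence of rows starts at $O$ and has the table of the comb, then its last row is isomorphic to $O\oplus\bigoplus_kW_k$ for some filling.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:stacking} and~\ref{lem:split}, the composite map across each block is injective or surjective, with the same cokernel or kernel as in Lemma~\ref{lem:build}.

The row after Create vanishes at column $0$, so it is the direct sum of $O$ and the cokernel. By \eqref{eq:band}, it is $O\oplus F^0[a^0]/F^q[a^q]$ for two flags in relative position $\pi$.

We continue by descending induction on $k$, absorbing the teeth already found into $O$. Consider the maps $X\hookrightarrow X'\twoheadrightarrow X''$ across Cone$(k)$ and Separate$(k)$, where $X=O\oplus F^0[a^0]/F^k[a^k]$. Their cokernel and kernel are
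\[
C\cong\bigoplus_i\intv[t^k_i,a^{k-1}_i),\qquad N\cong\bigoplus_i\intv[u^k_i,a^k_i).
\]
Regard $X$ and $N$ as submodules of $X'$, and let $\psi\colon N\to C$ be the composite through $X'$. The map $X\to X''$ has kernel $X\cap N=\Ker\psi$ and cokernel $X'/(X+N)=\Coker\psi$.

\paragraph{Identifying $N$}
Let $\delta=k\ell$. For $x\geq\delta$ we have $C(x)=0$, so $X'(x)=X(x)$. Since $X(\delta)=E$ and $\dim N(\delta)=\ell$, we get $N(\delta)=E$. In the direct sum $N$, the image of $N(u^k_i)\to N(\delta)$ equals the kernel of $N(\delta)\to N(a^k_i)$. That kernel can be computed in $X$, where it is $F^k_i$. Hence $N=F^k[u^k]/F^k[a^k]$.

\paragraph{Identifying $C$}
Since $X(0)=0$, comparing dimensions shows that $\psi$ is bijective at column $0$. We use it to identify $C(0)$ with $N(0)=E$. Let $G_i\subseteq E$ be the image of $C(t^k_i)\to C(0)$, which is also the kernel of $C(0)\to C(a^{k-1}_i)$. Then $G$ is a flag and $C=G[t^k]/G[a^{k-1}]$.

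The maps of $N$ and $C$ are injective up to column $0$. So for $x\leq0$, the map $\psi_x$ is an inclusion $F^k[u^k](x)\subseteq G[t^k](x)$. For $0\leq x\leq\delta$, it is the projection $E\to E/G[a^{k-1}](x)$.

\paragraph{Identifying $X''$}
On $J_k$ we have $X=0$, so $X''=\Coker\psi=G[t^k]/F^k[u^k]$. On the other negative columns $\psi$ is bijective, so $X''\cong O$ there.

For $0\leq x\leq\delta$, the map $X(x)\to X''(x)$ is surjective with kernel $X(x)\cap N(x)$. Both $X(x)$ and $N(x)$ map injectively to $X'(\delta)=E$. The first has image $F^0[a^0](x)$, and $\Ker\psi_x$ has image $G[a^{k-1}](x)$. Hence $G[a^{k-1}]\subseteq F^0[a^0]$, and $X''=F^0[a^0]/G[a^{k-1}]$ on these columns. For $x\geq\delta$, both $X''$ and this quotient vanish.

The module $X''$ is zero at column $0$ and at both ends of $J_k$, so it is the direct sum of the three pieces just found. If $k>1$, we set $F^{k-1}=G$. If $k=1$, the inclusion $G[a^0]\subseteq F^0[a^0]$ shows that $G=F^0$. In both cases $X''\cong O\oplus W_k\oplus Y_{k-1}$, which completes the induction.
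\end{proof}

Given several combs, we place their tables in consecutive ranges of rows, ending at row $0$. We continue each sequence of Lemma~\ref{lem:build} by identity maps up to row $0$. The direct sum of these sequences is a lower half whose table is the sum of the tables of the combs.

\section{Consequences on the faces of the cone}\label{sec:faces}

Let $\mathcal{D}$ be a pointed rational polyhedral cone. Evaluating a list of its defining inequalities identifies $\mathcal D$ with $\{z\in\RR^g_{\geq0}:Az=0\}$ for some integer matrix $A$. Theorem~\ref{thm:faces} is therefore contained in the following statement.

\begin{theorem}\label{thm:monoid}
Let $A$ be an integer matrix with $g$ columns. There are tables $\sigma_1,\dots,\sigma_g$ with entries in $\{0,1\}$ and nonempty disjoint supports, and a face of the cone of Betti tables of $2$D persistence modules, such that the Betti tables in this face are exactly the sums $\sum_jz_j\sigma_j$ with $z\in\NN^g$ and $Az=0$.
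\end{theorem}
\begin{proof}
Write $A=A^+-A^-$ with nonnegative integer matrices. Let $P$ and $Q$ be obtained by placing the $g\times g$ identity matrix on top of $A^+$ and of $A^-$. Then $Pz=Qz'$ if and only if $z=z'$ and $Az=0$. Let $r$ be the number of rows of $P$, and put $c_e=-6e$ for $e=1,\dots,r$.

\paragraph{The two halves}
For each $j$, take a comb with $\ell=1$ having, for every $e$, exactly $P_{ej}$ teeth with $t^k=(c_e)$ and $u^k=(c_e+1)$. It has a unique filling. We obtain lower halves $L_j$ whose tables $\tau_j$ occupy disjoint ranges of rows. Row $0$ of $L_j$ is $\bigoplus_e\intv[c_e,c_e+1)^{P_{ej}}$.

Apply the same construction to $Q$ with its rows in reverse order, and dualize with $c=-6(r+1)$. This gives upper halves $L'_j$ with tables $\tau'_j$, where row $0$ of $L_j'$ is $\bigoplus_e\intv[c_e,c_e+1)^{Q_{ej}}$. Put $\sigma_j=\tau_j+\tau'_j$.

Define a face by two conditions: $\beta$ vanishes outside the supports of the $\sigma_j$, and $H_\beta$ vanishes outside the supports of the $L_j$ and $L'_j$. If $z\in\NN^g$ and $Az=0$, then $\bigoplus_jL_j^{z_j}$ and $\bigoplus_j(L'_j)^{z_j}$ have isomorphic rows $0$. Stacking them gives a module in this face, with table $\sum_jz_j\sigma_j$.

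\paragraph{Tying the multiplicities}
Conversely, let $\beta$ be a Betti table in the face. By \eqref{eq:hilbert}, the alternating sum along any row of $\beta$ is zero, so the two entries of each row are equal. Fix a lower comb with $q$ teeth. Let $\lambda$, $\mu_k$ and $\nu_k$ be the values of $\beta$ in its rows Create, Cone$(k)$ and Separate$(k)$.

The function $H_\beta$ vanishes at column $0$ before Cone$(k)$ and after Separate$(k)$. Its change there is $\mu_k-\nu_k$, so $\mu_k=\nu_k$.

It also vanishes at all columns $x\geq0$ just before the comb and in its last row. So within the rows of the comb, the alternating sum along each positive column is zero. The columns $1,\dots,q+1$ give
\[
\lambda=\mu_1,\qquad \nu_k=\mu_{k+1}\quad(1\leq k<q),\qquad\nu_q=\lambda.
\]
Thus all these values are equal.

It follows that $\beta=\sum_jz_j\tau_j$ in the rows $y\leq0$, for some $z\in\NN^g$. By \eqref{eq:hilbert}, a module with table $\beta$ has dimension $(Pz)_e$ at $(c_e,0)$. The same argument for the dual module shows that $\beta=\sum_jz'_j\tau'_j$ in the rows $y\geq1$, and that this dimension is $(Qz')_e$. Hence $Pz=Qz'$, as required.
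\end{proof}

Taking for $A$ a matrix whose kernel is spanned by a given positive vector, we obtain the following.

\begin{corollary}
For every nonempty finite set $T$ of positive integers, some extremal ray of the cone is spanned by a Betti table whose set of nonzero entries is $T$.
\end{corollary}

Already for $A=(1\ \ {-2})$, the table spanning the ray has a column with three nonzero entries. So the criterion of \cite{BEK} does not produce all extremal rays.

\section{Tables with no module}\label{sec:np}

In this section we use combs with $\ell=2$ and $\ell=3$. All their teeth are supported in two adjacent columns $c,c+1$, with dimension one in each. We call such a tooth \emph{on} if it is $\intv[c,c+2)$, and \emph{off} if it is $\intv[c,c+1)\oplus\intv[c+1,c+2)$. Duality preserves both states.

\subsection{Clauses and variables}

Write $F=F^{k-1}$ and $G=F^k$. We use three kinds of teeth.
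\begin{center}
\begin{tabular}{l|c|c|c|c}
kind & $t^k-c$ & $u^k-c$ & requires & is on if and only if\\\hline
plain ($\ell=2$) & $(0,1)$ & $(1,2)$ & nothing & $F_1\neq G_1$\\
positive ($\ell=3$) & $(0,1,3)$ & $(1,2,3)$ & $F_2=G_2$ & $F_1\neq G_1$\\
negative ($\ell=3$) & $(-1,0,1)$ & $(-1,1,2)$ & $F_1=G_1$ & $F_2\neq G_2$
\end{tabular}
\end{center}
The fourth column spells out the condition $G[u^k]\subseteq F[t^k]$. The map of the tooth from column $c$ to column $c+1$ is, respectively,
\[
F_1\to E/G_1,\qquad F_1\to F_2/G_1,\qquad F_2/F_1\to E/G_2,
\]
which gives the last column. In all cases the window lies in $[c-2,c+3]$.

A \emph{clause comb} has $\ell=2$, three plain teeth, and $\pi$ the transposition. A \emph{variable comb} has $\ell=3$, $\pi$ the identity, and four teeth, which are positive for $k=1,3$ and negative for $k=2,4$.

\begin{lemma}\label{lem:gadgets}
\leavevmode
\begin{enumerate}
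\item The fillings of a clause comb realize exactly the patterns in which at least one tooth is on.
\item In a filling of a variable comb, a positive and a negative tooth are never both on. There is a filling in which exactly the positive teeth are on, and one in which exactly the negative teeth are on.
\end{enumerate}
\end{lemma}
\begin{proof}
A filling of a clause comb is a sequence of four lines in $K^2$ whose first and last members differ. A tooth is on when the corresponding consecutive lines differ. So some tooth is on. Every such pattern occurs, because $K^2$ contains at least three lines.

In a variable comb $F^4=F^0$. The requirements of the teeth force the flags $F^0,\dots,F^3$ to have the form
\[
(U\subset V),\quad(U'\subset V),\quad(U'\subset V'),\quad(U\subset V')
\]
for lines $U,U'$ and planes $V,V'$ in $K^3$. The positive teeth are on when $U\neq U'$, and the negative teeth are on when $V\neq V'$. Since $U+U'\subseteq V\cap V'$, these cannot both hold. Either one can hold alone.
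\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
The input is an integer table, given as an array on $B^+$. An integer solution of \eqref{eq:A}--\eqref{eq:D} is a certificate. Its entries are bounded by the values of $H_\beta$, so the problem is in NP.

For hardness we use the following NP-complete problem \cite{BKS}: decide the satisfiability of a formula in which each clause has three literals, and each variable occurs exactly twice positively and twice negatively.

Number the occurrences of literals by $e=1,\dots,r$, and assign to $e$ the columns $c_e=-6e$ and $c_e+1$. The ranges $[c_e-2,c_e+3]$ are pairwise disjoint. For the rows $y\leq0$, take one variable comb per variable, with its positive and negative teeth at its positive and negative occurrences. For the rows $y\geq1$, take one clause comb per clause, with teeth at the columns $c_{r+1-e}$ for its occurrences $e$, and dualize with $c=-6(r+1)+1$. This moves the tooth of $e$ to the columns $c_e,c_e+1$. Let $\beta$ be the resulting table. It can be computed in polynomial time.

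\paragraph{A satisfying assignment gives a module}
By Lemma~\ref{lem:gadgets}, we can fill all the combs so that a tooth is on exactly when its literal is true. The two halves given by Lemma~\ref{lem:build} then have isomorphic rows $0$. Stacking them gives a module with table $\beta$.

\paragraph{A module gives a satisfying assignment}
Let $M$ have table $\beta$. Apply Lemma~\ref{lem:rigid} to the variable combs in turn, starting with $O=0$. It shows that row $0$ of $M$ is the direct sum of the teeth of fillings of these combs. Applying it to $M^\vee$ shows that the same row is the direct sum of the teeth of fillings of the clause combs.

Declare a variable true if one of its positive teeth is on. By Lemma~\ref{lem:gadgets}, every literal whose tooth is on is then true, and every clause contains such a literal.

\paragraph{The double is always a Betti table}
Fill each variable comb in the two ways given by Lemma~\ref{lem:gadgets}, and take the direct sum of the resulting lower halves. Fill each clause comb with the patterns (on, off, off) and (off, on, on), and take the direct sum of the resulting upper halves. In both halves, row $0$ has one tooth on and one tooth off at every occurrence. Stacking gives a module with table $2\beta$.
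\end{proof}

Applying the construction to an unsatisfiable formula gives the following.

\begin{corollary}
There is a table $\beta$ with entries in $\{0,1\}$ such that $2\beta$ is the Betti table of a $2$D persistence module over every field, while $\beta$ is a Betti table over no field.
\end{corollary}

\section{$n$D persistence modules}\label{sec:nD}

It is known that multigraded resolutions are closely related to representations of matroids \cite{Tchernev}. We show that four parameters suffice to encode all matroids. As in the vertical collections of \cite{BE}, we place our objects at points with a constant sum of coordinates, so that no two of them are comparable.

\begin{lemma}\label{lem:four}
Let $v,u_i,u'_j,s_{ij}$, for $1\leq i,j\leq\ell$, be nonnegative integers with $\max\{u_i,u'_j\}\leq s_{ij}\leq\min\{u_i+u'_j,v\}$. One can compute an integer table $\beta$ on $\ZZ^4$ with the following property. For $c\geq1$, the table $c\beta$ is a Betti table over $K$ if and only if there are subspaces $U_i,U'_j$ of a $K$-vector space $V$ with
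\begin{equation}\label{eq:arr}
\dim V=cv,\quad\dim U_i=cu_i,\quad\dim U'_j=cu'_j,\quad\dim(U_i+U'_j)=cs_{ij}.
\end{equation}
For this table, the ``only if'' direction holds over every field.
\end{lemma}
\begin{proof}
Let $L=2\ell+2$ and $g_i=(2i,L-2i)$. Given subspaces satisfying \eqref{eq:arr} and $p\in[0,L]^2$, put
\[
A(p)=\begin{cases}U_i&\text{if }p=g_i,\\ V&\text{if }p_1+p_2>L,\\0&\text{otherwise.}\end{cases}
\]
Define $A'$ in the same way from the $U'_j$. Let $M(p,p')=A(p)+A'(p')$ on $[0,L]^4$, with inclusions as maps, and let $M$ vanish elsewhere.

A unit square contains at most one point $g_i$. So the Koszul complex of $M$ in a given degree involves at most one $U_i$ and one $U'_j$. A single pair of subspaces with the dimensions \eqref{eq:arr} always exists, by the hypothesis. It is unique up to isomorphism, and it is the direct sum of $c$ copies of the pair for $c=1$. We can thus define $\beta$ one degree at a time, by computing the Koszul homology for such a pair with $c=1$ over the prime field of $K$. Whenever $M$ exists, it has table $c\beta$.

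The following properties of $\beta$ can be checked one degree at a time, so they hold whether or not $M$ exists. The function $cH_\beta$ is the dimension function prescribed for $M$ by \eqref{eq:arr}. The entry $\beta_4$ vanishes except at $(L+1,\dots,L+1)$. Finally, $\beta_0(g_i,g_j)=0$.

Now let $N$ be a module with table $c\beta$ over any field. It is supported in $[0,L]^4$. The condition on $\beta_4$ says that its socle lies at $(L,\dots,L)$. Every nonzero homogeneous element has a nonzero multiple in the socle, so all the spaces $N(p,p')$ embed in $V=N(L,\dots,L)$. Put $U_i=N(g_i,0)$ and $U'_j=N(0,g_j)$.

At each of the four immediate predecessors of $(g_i,g_j)$, the space of $N$ contains $U_i$ or $U'_j$, and is equal to it by dimension. Since $\beta_0(g_i,g_j)=0$, we get $N(g_i,g_j)=U_i+U'_j$. This gives \eqref{eq:arr}.
\end{proof}

A matroid with rank function $\rho$ is \emph{multilinear over $K$} if, for some $c\geq1$, there are subspaces $U_e$ indexed by its elements with $\dim\sum_{e\in S}U_e=c\rho(S)$ for every subset $S$. K\"uhne and Yashfe \cite{KY} proved that, for any field $K$, no algorithm decides whether a given matroid is multilinear over $K$.

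\begin{proof}[Proof of Theorem~\ref{thm:four}]
First let $n=4$. Apply Lemma~\ref{lem:four} with both families indexed by the subsets of the matroid, $v$ its rank, $u_S=u'_S=\rho(S)$ and $s_{ST}=\rho(S\cup T)$.

A multilinear representation gives a solution of \eqref{eq:arr}, by taking sums of subspaces. Conversely, in any solution the equations for $(S,S)$ give $U_S=U'_S$. Those for $S\subseteq T$ then give $U_S\subseteq U_T$, and the remaining ones give $U_{S\cup T}=U_S+U_T$. So $\beta$ lies in the cone if and only if the matroid is multilinear. This proves undecidability.

For the characteristic, consider the Fano matroid, with elements $1$, $2$, $3$, $12$, $13$, $23$, $123$. It is representable in characteristic $2$. In any multilinear representation we may identify $U_1+U_2+U_3$ with $(K^c)^3$ so that $U_{123}$ is the diagonal. Then $U_{ij}=(U_i+U_j)\cap(U_k+U_{123})$ for $\{i,j,k\}=\{1,2,3\}$. The three spaces $U_{ij}$ consist of the vectors $(x,x,0)$, $(x,0,x)$ and $(0,x,x)$, and their sum has dimension $2c$ only in characteristic $2$. The table built from this matroid in characteristic $2$ therefore lies in the cone in that characteristic and in no other.

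For $n>4$, regard a $4$D module as supported in $\ZZ^4\times\{0\}$. Its new Koszul complex is obtained by tensoring with an exterior algebra with zero differential. So its new table is an injective linear function of the old one, independent of the field. By \eqref{eq:hilbert}, any module with a multiple of this new table is supported in $\ZZ^4\times\{0\}$. Both statements follow from the case $n=4$.
\end{proof}

\section{Discussion}

For two parameters we have characterized the Betti tables and their cone, and determined which cones occur as faces. The proof of Theorem~\ref{thm:main} is constructive: it builds a module from an integer solution one row at a time. Our description uses auxiliary unknowns, and we have not listed the facets in the entries of the table alone.

A table with zero or two entries on each grid line is a grid diagram of a link. Following barcodes across such a table is analogous to following a normal ruling along a Legendrian front \cite{HR}, and describing a row by two flags is familiar from the sheaf theory of such fronts \cite{STZ}. These ideas guided Sections~\ref{sec:inequalities} and~\ref{sec:combs}, although we use no result from that theory.

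The case of three parameters remains open. The proof of Theorem~\ref{thm:main} depends on the rows having barcodes, which fails when the rows are $2$D modules. The proof of Theorem~\ref{thm:four} uses two parameters for each of two families of subspaces. We do not know whether the cone for three parameters is locally polyhedral, or whether membership in it is decidable.

\begin{thebibliography}{99}
\bibitem{BL} U.~Bauer and M.~Lesnick. Induced matchings and the algebraic stability of persistence barcodes. \emph{J. Comput. Geom.} 6(2):162--191, 2015.
\bibitem{BEK} C.~Berkesch, D.~Erman and M.~Kummini. Three flavors of extremal Betti tables. In \emph{Commutative Algebra}, Springer, 2013.
\bibitem{BKS} P.~Berman, M.~Karpinski and A.~D. Scott. Approximation hardness of short symmetric instances of MAX-3SAT. ECCC Report TR03-049, 2003.
\bibitem{BBK} H.~B. Bjerkevik, M.~B. Botnan and M.~Kerber. Computing the interleaving distance is NP-hard. \emph{Found. Comput. Math.} 20(5):1237--1271, 2020.
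\bibitem{BF} M.~Boij and G.~Fl\o ystad. The cone of Betti diagrams of bigraded artinian modules of codimension two. In \emph{Combinatorial Aspects of Commutative Algebra and Algebraic Geometry}, Abel Symposia 6, Springer, 2011.
\bibitem{BS} M.~Boij and J.~S\"oderberg. Graded Betti numbers of Cohen--Macaulay modules and the multiplicity conjecture. \emph{J. Lond. Math. Soc.} 78:85--106, 2008.
\bibitem{BE} M.~Buchet and E.~G. Escolar. Every 1D persistence module is a restriction of some indecomposable 2D persistence module. \emph{J. Appl. Comput. Topol.} 4:387--424, 2020.
\bibitem{CZ} G.~Carlsson and A.~Zomorodian. The theory of multidimensional persistence. \emph{Discrete Comput. Geom.} 42:71--93, 2009.
\bibitem{ES} D.~Eisenbud and F.-O. Schreyer. Betti numbers of graded modules and cohomology of vector bundles. \emph{J. Amer. Math. Soc.} 22:859--888, 2009.
\bibitem{Erman} D.~Erman. The semigroup of Betti diagrams. \emph{Algebra Number Theory} 3:341--365, 2009.
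\bibitem{ErmanSam} D.~Erman and S.~V Sam. Questions about Boij--S\"oderberg theory. In \emph{Surveys on Recent Developments in Algebraic Geometry}, Proc. Sympos. Pure Math. 95, AMS, 2017.
\bibitem{Floystad} G.~Fl\o ystad. Boij--S\"oderberg theory: introduction and survey. In \emph{Progress in Commutative Algebra 1}, de Gruyter, 2012.
\bibitem{HR} M.~B. Henry and D.~Rutherford. Ruling polynomials and augmentations over finite fields. \emph{J. Topol.} 8:1--37, 2015.
\bibitem{KT} A.~Knutson and T.~Tao. The honeycomb model of $GL_n(\mathbb{C})$ tensor products I: proof of the saturation conjecture. \emph{J. Amer. Math. Soc.} 12:1055--1090, 1999.
\bibitem{KY} L.~K\"uhne and G.~Yashfe. Representability of matroids by $c$-arrangements is undecidable. \emph{Israel J. Math.} 252:95--147, 2022.
\bibitem{LW} M.~Lesnick and M.~Wright. Computing minimal presentations and bigraded Betti numbers of 2-parameter persistent homology. \emph{SIAM J. Appl. Algebra Geom.} 6:267--298, 2022.
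\bibitem{Schrijver} A.~Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.
\bibitem{STZ} V.~Shende, D.~Treumann and E.~Zaslow. Legendrian knots and constructible sheaves. \emph{Invent. Math.} 207:1031--1133, 2017.
\bibitem{Tchernev} A.~Tchernev. Representations of matroids and free resolutions for multigraded modules. \emph{Adv. Math.} 208:75--134, 2007.
\end{thebibliography}

\appendix
\section{Appendix}\label{appendix}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Suppose that $U$ exists. The jumps of a subspace are at most those of any subspace containing it. This gives $0\leq k_i\leq p_i$ and, applied to $U\cap Z$, the upper bound. The lower bound follows from
\[
\dim(U\cap Z\cap P_l)\geq\dim(U\cap P_l)+\dim(Z\cap P_l)-\dim P_l.
\]

Conversely, choose a basis of $P$ with $p_i$ vectors of \emph{level} $i$, such that $P_l$ is spanned by the vectors of level at most $l$, and $Z$ is spanned by a subset $\mathcal Z$ of the basis. Choose a subset $\mathcal U$ of the basis with $k_i$ vectors of level $i$, of which $\min\{z_i,k_i\}$ belong to $\mathcal Z$. Call a basis vector \emph{shared} if it lies in both subsets, and \emph{free} if it lies in neither. At level $i$, the number of shared vectors minus the number of free vectors is $z_i+k_i-p_i$.

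Join each shared vector to all free vectors of the same or a lower level. The neighbourhoods in this bipartite graph are nested. By the deficiency form of Hall's theorem, a maximum matching leaves exactly
\[
\max_{0\leq l\leq r}\sum_{i\leq l}(z_i+k_i-p_i)
\]
shared vectors unmatched. There are $\sum_i\min\{z_i,k_i\}$ shared vectors in total. After deleting some edges, we obtain a matching that leaves exactly $s$ of them unmatched.

In $\mathcal U$, replace each matched vector $e$ by $e+f$, where $f$ is its partner, and let $U$ be the span of the result. The $k_i$ vectors coming from level $i$ lie in $P_i$ and are linearly independent modulo $P_{i-1}$. So $U$ has jumps $k_i$. The partners are distinct and lie outside $\mathcal Z\cup\mathcal U$, so $U\cap Z$ is spanned by the $s$ unmatched shared vectors.
\end{proof}

\end{document}
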